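\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,tikz,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\LL}{\mathcal{L}}

\title{The first Milnor monodromy of a real arrangement\\ has order dividing three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for a real arrangement of $n$ hyperplanes of rank at least three, the monodromy on the first cohomology of the Milnor fiber has characteristic polynomial $(t-1)^{n-1}$ or $(t-1)^{n-1}(t^2+t+1)$. In particular, Yoshinaga's conjecture that the eigenvalues are cube roots of unity for simplicial arrangements holds for all real arrangements. The proof uses convex tilings of the sphere attached to cohomology classes.

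We also show that a complex rank one local system with nontrivial monodromy around every line of an essential real line arrangement has $\dim H^1\leq 1$, and we prove a vanishing theorem for local systems and Aomoto complexes over arbitrary fields.
\end{abstract}

\tableofcontents

\section{Introduction}

The cohomology of rank one local systems on arrangement complements appears in the theory of hypergeometric integrals and in the topology of Milnor fibers. For a generic local system it is concentrated in the top degree. A basic problem is to describe the exceptions.

Let $\A=\{H_1,\dots,H_n\}$ be an arrangement of lines in $\PP^2_\C$, with defining linear forms $\alpha_1,\dots,\alpha_n$ and complement $M$. We assume that $\A$ is \emph{essential}, that is, the lines have no common point. We call $\A$ \emph{real} if the $\alpha_j$ have real coefficients. The Milnor fiber is $F=\{\alpha_1\cdots\alpha_n=1\}\subset\C^3$, and its monodromy is the multiplication by $e^{2\pi i/n}$. For $\lambda^n=1$, the $\lambda$-eigenspace of the monodromy is
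\begin{equation}\label{eq:eigen}
H^1(F,\C)_\lambda\simeq H^1(M,\LL_\lambda),
\end{equation}
where $\LL_\lambda$ has monodromy $\lambda$ around each line (\cite{CS}). The eigenvalue $1$ has multiplicity $n-1$.

The vanishing theorem of Cohen, Dimca and Orlik \cite{CDO} applies to (\ref{eq:eigen}) when some line contains no resonant point. Bailet and Yoshinaga \cite{BY} used chambers to prove its analogue for Aomoto complexes of real arrangements over any coefficient ring. These criteria give no information when every line contains a resonant point. Nevertheless, Yoshinaga \cite{Y1} observed that in all known real examples the eigenvalues are cube roots of unity. He conjectured this for simplicial arrangements and for arrangements with a sharp pair (see \cite[\S 1]{BS}). A pair of lines is sharp if one of the two regions it bounds in $\PP^2_\R$ contains no intersection point. For such arrangements the following is known.

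\begin{theorem}\label{thm:sharp}
{\rm(\cite{Y1,XY})}
Let $\A$ be real with a sharp pair. If a rank one local system $\LL$ has nontrivial monodromy around every line, then $\dim H^1(M,\LL)\leq1$. Moreover $H^1(F,\C)_\lambda=0$ if $\lambda$ has even order.
\end{theorem}

Papadima and Suciu \cite{PS} conjectured that eigenvalues of prime power order at least five never occur. Recently Xie, Yu and Zheng bounded the orders by combining the Hodge index theorem with inequalities of Hirzebruch and Shnurnikov.

\begin{theorem}\label{thm:xyz}
{\rm(\cite{XYZ})}
The eigenvalues on $H^1(F,\C)$ have order at most $5$. If $\A$ is real, they have order at most $4$.
\end{theorem}

Together these theorems settle the sharp pair conjecture. For a general real arrangement, and even for a simplicial one, they leave open the orders $2$ and $4$ and the multiplicities. Our main result answers both questions.

\begin{theorem}\label{thm:intro}
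{\rm(Theorem \ref{thm:main})}
If $\A$ is real, the characteristic polynomial of the monodromy on $H^1(F,\C)$ is
\[
(t-1)^{n-1}\qquad\text{or}\qquad (t-1)^{n-1}(t^2+t+1).
\]
In particular, $b_1(F)$ is $n-1$ or $n+1$.
\end{theorem}

Along the way we remove the sharp pair hypothesis from the bound $\dim H^1(M,\LL)\leq 1$ for complex local systems (Theorem \ref{thm:one}). We also show that, over any field, nonvanishing requires a resonant point of multiplicity three or four (Theorem \ref{thm:van}). We do not decide whether the intersection lattice determines which of the two polynomials occurs.

Theorems \ref{thm:sharp} and \ref{thm:xyz} are not used in the proofs, but several of our tools have precedents. Our description of cohomology classes by sectors is dual to the presentation of Xie and Yu \cite{XY}, and is close to Yoshinaga's resonant bands \cite{Y1}. Counting with Euler's formula goes back to Melchior \cite{Me}, and Torielli and Yoshinaga \cite{TY} used an argument of Sylvester--Gallai type to exclude real $4$-nets. The Hodge index theorem is applied to products of $1$-forms on a cyclic cover in \cite{XYZ}; here we combine it with complex conjugation.

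The contents are as follows.

In \S\ref{sec:prelim}, we attach to a cohomology class a set of marked sectors of the real picture, and explain how such sets produce convex tilings of the sphere.

In \S\ref{sec:results}, we state the results and reduce them to three assertions.

These assertions are proved in \S\ref{sec:proofs}. The longest proof is the exclusion of order four, which is a discharging argument on a two-colored tiling.

\section{Notations and Preliminaries}\label{sec:prelim}

\subsection{Local systems and Aomoto complex}

From now on $\A$ is an essential real line arrangement and $\K$ is a field. A \emph{vertex} is an intersection point $p$ of lines of $\A$. We denote its multiplicity by $m_p$, and by $M_p$ the intersection of $M$ with a small ball around $p$.

A rank one $\K$-local system $\LL$ on $M$ is given by its monodromies $q_j\in\K^\times$ around $H_j$, with $\prod q_j=1$. We put $q_p=\prod_{H_j\ni p}q_j$. We call $\LL$ \emph{nowhere trivial} if $q_j\neq1$ for all $j$.

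The Orlik--Solomon algebra $A^\bullet_\K=H^\bullet(M,\K)$ has $A^1_\K=\{\sum a_je_j\mid\sum a_j=0\}$. For $\omega=\sum\lambda_je_j\in A^1_\K$, the \emph{Aomoto complex} is $(A^\bullet_\K,\omega\wedge)$. We put $\lambda_p=\sum_{H_j\ni p}\lambda_j$, and define $a_p$ in the same way. It is standard (see \cite{Fa}) that $\sum a_je_j$ is a cocycle if and only if
\begin{equation}\label{eq:cocycle}
\lambda_pa_j=a_p\lambda_j\quad\text{for all vertices $p$ and all $H_j\ni p$.}
\end{equation}

\subsection{Chambers and markings}

We lift the real picture to the sphere $S^2$, and keep the words line and vertex for the lifts. The chambers are convex polygons, each contained in an open hemisphere. Their sides are called \emph{walls}. At a vertex $p$ there are $2m_p$ \emph{rays}, which bound $2m_p$ \emph{sectors}. Each sector belongs to one chamber. The sector opposite to $\sigma$ at $p$ is denoted by $-\sigma$. Two sectors $\sigma,\sigma'$ at $p$ are \emph{separated} if no two of $\sigma,\sigma',-\sigma,-\sigma'$ have a common ray.

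\begin{definition}
A \emph{marking} is a set of sectors with the following properties.
\begin{itemize}
\item[(M1)] No chamber has exactly one marked sector.
\item[(M2)] Let $p$ have a marked sector, and number the lines through $p$ cyclically by $j\in\Z/m_p$. Then there are elements $\varphi_j$ and $c_j\neq0$ of some field, with $\sum c_j=\sum c_j\varphi_j=0$, such that each of the two sectors between the lines $j$ and $j+1$ is marked if and only if $\varphi_j\neq\varphi_{j+1}$.
\end{itemize}
\end{definition}

In (M2), if all the $\varphi_j$ but one are equal, then all are equal. Hence a vertex with a marked sector has $m_p\geq3$. If $m_p\geq4$, it has two separated marked sectors.

Let $\LL$ be nowhere trivial. A class $\xi\in H^1(M,\LL)$ is the class of an $\LL$-torsor, that is, a flat bundle of affine lines. Its monodromy $\rho$ is an affine action of $\pi_1(M)$ on $\K$, which has a fixed point if and only if $\xi=0$. For a wall $e$ of a chamber $C$, let $\gamma_e$ be the meridian around $e$ based in $C$. Then $\rho(\gamma_e)$ has a unique fixed point $\varphi_C(e)$ in the fiber over $C$. We mark the sector of $C$ between consecutive walls $e,e'$ if $\varphi_C(e)\neq\varphi_C(e')$.

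\begin{proposition}\label{prop:mark}
This is a marking, and it is nonempty if $\xi\neq0$. A vertex $p$ has a marked sector if and only if $\xi|_{M_p}\neq0$, and in that case $q_p=1$.
\end{proposition}

\begin{proof}
A cyclic sequence cannot change its value exactly once, which gives (M1).

Put $m=m_p$. Up to homotopy, $M_p$ is a circle bundle over $\PP^1_\C$ minus $m$ real points, and the class $\zeta$ of the circle is central in $\pi_1(M_p)$. Hence $\rho(\zeta)$ fixes the fixed point of every local meridian. If $q_p\neq1$, all these points coincide, so $\xi|_{M_p}=0$ and no sector at $p$ is marked.

If $q_p=1$, then $\rho(\zeta)$ is the identity and the torsor descends to the punctured line. Opposite sectors project to the same real interval. Number the lines through $p$ cyclically, trivialize the torsor over the upper half plane, and let $\varphi_j$ be the fixed point of the $j$-th meridian. The product of the meridians is trivial, which means that
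\begin{equation}\label{eq:local}
\sum_{j=1}^m q_1\cdots q_{j-1}(1-q_j)\,\varphi_j=0.
\end{equation}
This proves (M2). It also identifies $H^1(M_p,\LL)$ with the $(m-2)$-dimensional space of solutions of (\ref{eq:local}) modulo constants.

Suppose that no sector is marked. Then the torsor has exactly one flat section on the local complement of each point of $\bigcup H_j$. These sections glue over $U\cap M$ for some neighborhood $U$ of $\bigcup H_j$. The set $U$ contains a generic line $\ell$, and $\pi_1(\ell\cap M)\to\pi_1(M)$ is surjective by the Lefschetz theorem. Thus $\xi=0$.
\end{proof}

\begin{proposition}\label{prop:markA}
Suppose that all $\lambda_j\neq0$ and $H^1(A^\bullet_\K,\omega\wedge)\neq0$. Then there is a nonempty marking such that $\lambda_p=0$ at every vertex with a marked sector.
\end{proposition}

\begin{proof}
Take a cocycle $\sum a_je_j\notin\K\omega$ and put $\varphi_j=a_j/\lambda_j$. Mark the sectors bounded by two lines with different values of $\varphi$. Since any two lines meet, some sector is marked, and (M1) is clear. By (\ref{eq:cocycle}), a vertex with a marked sector has $\lambda_p=a_p=0$. So (M2) holds with $c_j=\lambda_j$.
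\end{proof}

\subsection{Tilings}

Consider a nonempty graph on $S^2$ whose \emph{edges} are geodesic segments, each joining two vertices of one chamber, and meeting each other only at endpoints. We call the endpoints \emph{nodes}, and the closures of the complementary regions \emph{tiles}. Two consecutive edges at a node bound a \emph{corner} of a tile.

\begin{proposition}\label{prop:tiling}
Suppose that at each node there are separated sectors $\sigma,\sigma'$ such that each of the closed sectors $\pm\sigma,\pm\sigma'$ contains an edge. Then the tiles are convex polygons with at least three corners, all of angle less than $\pi$. A line of $\A$ that meets the interior of a tile meets the tile in a diagonal.
\end{proposition}

\begin{proof}
Every open half plane at the node contains one of the four closed sectors, apart from its apex. So all corners have angle less than $\pi$. Each complementary region is therefore locally convex, hence convex. It is not a digon, because edges are shorter than $\pi$. The last assertion holds because no line crosses an edge at an interior point.
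\end{proof}

In particular, the numbers of nodes, edges and tiles satisfy $f_0-f_1+f_2=2$.

\section{Main results and strategy}\label{sec:results}

\subsection{Main theorems}

\begin{theorem}\label{thm:main}
Let $\A$ be an essential real line arrangement and $\lambda\neq1$. Then $H^1(F,\C)_\lambda=0$ if $\lambda^3\neq1$, and $\dim H^1(F,\C)_\lambda\leq1$ if $\lambda^3=1$.
\end{theorem}

Conjugate eigenvalues have the same multiplicity, so this gives Theorem \ref{thm:intro}. By the Lefschetz theorem, applied to a generic real section, the same statement holds for every real central arrangement of rank at least three.

\begin{theorem}\label{thm:one}
Let $\A$ be an essential real line arrangement. Every nowhere trivial complex rank one local system $\LL$ satisfies $\dim H^1(M,\LL)\leq1$.
\end{theorem}

\begin{theorem}\label{thm:van}
Let $\A$ be an essential real line arrangement and $\K$ any field.
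\begin{itemize}
\item[(a)] If $\LL$ is nowhere trivial and $q_p\neq1$ whenever $m_p\in\{3,4\}$, then $H^1(M,\LL)=0$.
\item[(b)] If all $\lambda_j\neq0$ and $\lambda_p\neq0$ whenever $m_p\in\{3,4\}$, then $H^1(A^\bullet_\K,\omega\wedge)=0$.
\end{itemize}
\end{theorem}

For $\omega=\sum e_j$, part (b) says that the Aomoto--Betti numbers of \cite{PS} vanish for real arrangements at all primes greater than $3$.

\begin{remark}
The braid arrangement of six lines has $\dim H^1(F,\C)_\lambda=1$ for $\lambda$ of order $3$, so both polynomials in Theorem \ref{thm:intro} occur. Reality is needed in Theorems \ref{thm:main} and \ref{thm:one}: the Hesse arrangement has eigenvalues $-1,\pm i$, each of multiplicity two (see \cite{PS}). Quadruple points cannot be omitted from Theorem \ref{thm:van}(b), as the icosidodecahedral arrangement shows in characteristic two \cite{Y2}.
\end{remark}

\subsection{Strategy for the proofs}\label{subsec:strategy}

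We will prove the following three assertions in \S\ref{sec:proofs}.

\begin{itemize}
\item[(i)] For every nonempty marking, there is a triple point with a marked sector, or a quadruple point with both marked and unmarked sectors.
\item[(ii)] Let $\LL$ be a nowhere trivial complex local system of finite order. If $\dim H^1(M,\LL)\geq2$, there is a two-dimensional subspace $V$ such that each restriction $V\to H^1(M_p,\LL)$ is zero or injective. If $\LL$ has order two, $\dim H^1(M,\LL)$ is even.
\item[(iii)] If $q_j=i$ for all $j$, then $\dim H^1(M,\LL)\neq1$.
\end{itemize}

Let us deduce the theorems. Theorem \ref{thm:van} follows from (i) and Propositions \ref{prop:mark} and \ref{prop:markA}.

Suppose that Theorem \ref{thm:one} fails. By \cite{BW}, the set of complex rank one local systems with $\dim H^1\geq2$ is a finite union of torsion translates of subtori. Being nowhere trivial is an open condition, so there is a counterexample $\LL$ of finite order. Take $V$ as in (ii). At a triple point the restriction of $V$ is zero, because $\dim H^1(M_p,\LL)\leq1$. At a quadruple point it is zero or an isomorphism. In the latter case none of the linear forms $\varphi_j-\varphi_{j+1}$ vanishes on $V$, because all four coefficients of (\ref{eq:local}) are nonzero. So the marking of a generic $\xi\in V$ contradicts (i).

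Finally, let $\lambda\neq1$ be an eigenvalue on $H^1(F,\C)$. It has multiplicity one by Theorem \ref{thm:one}, and order $2$, $3$ or $4$ by Theorem \ref{thm:van}(a). Order $2$ is excluded by (ii), and order $4$ by (iii) and conjugation. This proves Theorem \ref{thm:main}.

\section{Proofs}\label{sec:proofs}

Assertion (i) is proved in \S\ref{subsec:euler}, assertion (ii) in \S\ref{subsec:conj}, and assertion (iii) in \S\S\ref{subsec:colors}--\ref{subsec:discharge}.

\subsection{Counting angles}\label{subsec:euler}

Suppose that a nonempty marking violates (i). In each chamber with marked sectors, join the cyclically consecutive apices of these sectors by segments. If there are just two, we draw one segment. By (M1), every closed marked sector contains an edge. Every node has multiplicity at least four, so Proposition \ref{prop:tiling} applies.

Give a corner with $r$ rays in its interior the weight
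\[
w=2,\quad 3,\quad \tfrac{18}{5},\quad 4\qquad\text{for}\qquad r=0,\quad 1,\quad 2,\quad \geq3 .
\]
These rays are diagonals, so the tile has $j\geq r+3$ corners and $w\leq6(j-2)/j$. The total weight is therefore at most $12(f_1-f_2)=12f_0-24$. We get a contradiction by showing that the weights at each node $p$ add up to at least $12$.

If $m_p=4$, all sectors are marked, so $r\leq1$ for every corner. With $d\geq4$ edges at $p$, we have $d+\sum r\geq8$, and the sum of the weights is $2d+\sum r\geq12$.

Let $m_p\geq5$. Merging two adjacent corners does not increase the sum, since $2\leq w\leq4$. So we may keep only four edges, one in each of $\pm\sigma,\pm\sigma'$, where $\sigma,\sigma'$ are separated and marked. If no corner has $r=0$, we are done. A corner with $r=0$ is a single sector lying between two of the four chosen sectors. Its two neighboring corners then have $r\geq m_p-3\geq2$. If the fourth corner has $r\geq1$, the sum is at least $2+3+\frac{36}{5}>12$. If it has $r=0$, the two neighboring corners have $r\geq m_p-2\geq3$, and the sum is $12$. This proves (i).

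\subsection{Complex conjugation on a cyclic cover}\label{subsec:conj}

Let $\LL$ be as in (ii). Let $X$ be the blow-up of $\PP^2_\C$ at all vertices, $\iota:M\to X$ the inclusion, and $\pi:Y\to X$ the normal cyclic cover defined by $\LL$, with group $G$. The surface $Y$ has only quotient singularities, so its cohomology has a pure Hodge structure. We have $H^2(Y,\C)^G=H^2(X,\C)$, and $H^1(Y,\C)_\chi=H^1(X,\iota_*\LL)$ for the character $\chi$ of $G$ corresponding to $\LL$.

The sheaf $R^1\iota_*\LL$ vanishes along the strict transforms of the lines, and is locally constant on the rest of each exceptional curve $E_p$. So it has no nonzero global section, and the Leray sequence gives
\[
H^1(Y,\C)_\chi=H^1(M,\LL).
\]
If $\chi$ has order two, this space is stable under conjugation, which exchanges the types $(1,0)$ and $(0,1)$. Hence its dimension is even.

The cover is obtained by taking a root of a real rational function. So complex conjugation lifts to an antiholomorphic involution $\tau$ of $Y$ with $\tau g\tau=g^{-1}$ for $g\in G$. The antilinear involution $\xi\mapsto\overline{\tau^*\xi}$ preserves $H^1(Y,\C)_\chi$ and both of its Hodge components. If the dimension is at least two, we can therefore choose independent classes $\xi_1,\xi_2$, each of pure type, with $\tau^*\xi_j=\overline{\xi_j}$. Let $V$ be their span and put
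\[
\eta_{jk}=i\,\xi_j\cup\overline{\xi_k}\in H^2(X,\C).
\]
Then $\overline{\eta_{jk}}=\eta_{kj}$ and $\tau^*\eta_{jk}=-\eta_{kj}$. Since all vertices are real, $H^2(X,\C)$ is spanned by classes of real curves, and $\tau^*=-1$ on it. Thus $\eta_{jk}=\eta_{kj}$, and these classes are real.

We have $\eta_{jk}\eta_{jl}=0$ because $\xi_j^2=0$, and $\eta_{11}\eta_{22}=-\eta_{12}\eta_{21}=-\eta_{12}^2=0$. So the $\eta_{jk}$ span a totally isotropic subspace of $H^2(X,\R)$. The intersection form has exactly one positive eigenvalue, hence $\eta_{jk}=h_{jk}\eta$ for a single class $\eta$ and a real matrix $h=(h_{jk})$.

It follows that for every smooth compact curve $Z\subset Y$, the matrix $h_Z=\bigl(i\int_Z\xi_j\cup\overline{\xi_k}\bigr)$ is a multiple of $h$. If $Z$ is the preimage of a generic line, then $V$ injects into $H^1(Z,\C)$. Since the $\xi_j$ have pure type, $h_Z$ is then nondegenerate, and so is $h$.

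Now take $Z=\pi^{-1}(E_p)$. Either $h_Z$ is nondegenerate and $V\to H^1(Z,\C)$ is injective, or $h_Z=0$ and both $\xi_j$ vanish on $Z$. The Leray argument on a tubular neighborhood of $E_p$ gives $H^1(Z,\C)_\chi=H^1(M_p,\LL)$. This proves (ii).

\subsection{Order four: colors and parities}\label{subsec:colors}

For the rest of the paper we assume that all $q_j=i$ and $\dim H^1(M,\LL)=1$. We will reach a contradiction.

\begin{proposition}\label{prop:colors}
One can color the lines red and blue, using both colors, color the chambers black and white, and label the sectors of black chambers odd or even, invariantly under the antipodal map, so that the following hold.
\begin{itemize}
\item[(a)] Chambers with a common wall have different colors. All walls of a black chamber have the same color.
\item[(b)] If $p$ lies on lines of both colors, or has an odd sector, then $4$ divides $m_p$.
\item[(c)] Each black chamber has an even number of odd sectors.
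\item[(d)] At a quadruple point on lines of both colors, the four black sectors are alternately odd and even.
\end{itemize}
\end{proposition}

\begin{proof}
Take a nonzero class $\xi$ defined over $\Q(i)$. The image $\Gamma$ of its monodromy $\rho$ is generated by finitely many quarter turns with no common center. Its translation subgroup is a nonzero fractional ideal of $\Z[i]$, hence principal. After an affine change of coordinate,
\[
\Gamma=\{z\mapsto i^kz+t\mid k\in\Z,\ t\in(1+i)\Z[i]\}.
\]
The centers of the quarter turns in $\Gamma$ lie in $\Z[i]$, and $\Gamma$ preserves their two classes modulo $1+i$. Color each line by the class of the center of its meridians. Both colors occur, since otherwise all translations in $\Gamma$ would lie in $2\Z[i]$.

Take the base point in a chamber $C$. Complex conjugation $\tau$ acts on $\pi_1(M)$ and inverts $\gamma_e$ for each wall $e$ of $C$. The complex conjugate of $\rho\circ\tau$ has the same linear part as $\rho$ and no fixed point. Since $\dim H^1=1$, it is affinely conjugate to $\rho$. So there is an orientation reversing similarity $r_C$ of $\C$ with
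\[
r_C\,\rho(\gamma)\,r_C^{-1}=\rho(\tau\gamma)\qquad(\gamma\in\pi_1(M)).
\]
The centralizer of $\Gamma$ in the complex affine group is trivial, so $r_C$ is unique and $r_C^2=1$. Thus $r_C$ is a reflection. Its axis contains all the points $\varphi_C(e)$. Since $r_C$ normalizes $\Gamma$, the direction of the axis is a multiple of $\pi/4$. Call $C$ black if it is an odd multiple. Gaussian integers on such an axis are congruent modulo $1+i$, so the walls of a black chamber have one color.

If we move the base point across a wall $e$ by half of the meridian, $r_C$ is replaced by $\rho(\gamma_e)^{\pm1}r_C$. The axis turns by $\pi/4$. This proves (a).

Call the sector between walls $e,e'$ of a black chamber $C$ odd if $\varphi_C(e)-\varphi_C(e')$ is nonzero in $(1+i)\Z[i]/2\Z[i]\simeq\Z/2$. Then (c) is clear, and (b) follows from Proposition \ref{prop:mark}.

For (d), let the black sectors lie between the lines $1,2$ and between the lines $3,4$. Equation (\ref{eq:local}) reads
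\[
(1+i)(\varphi_1-\varphi_3)+i(\varphi_2-\varphi_1)-i(\varphi_4-\varphi_3)=0.
\]
The first term is not divisible by $2$, because the lines $1$ and $3$ have different colors. Hence exactly one of the other two terms is divisible by $2$.
\end{proof}

\subsection{Structure of tiles}\label{subsec:tiles}

In each chamber with walls of both colors, join the two endpoints of every maximal chain of blue walls by a segment. The nodes of the resulting graph are the vertices lying on lines of both colors.

A sector bounded by rays of different colors is white, so no two such sectors are adjacent. The edges at a node correspond bijectively to these sectors. By central symmetry their number is a positive multiple of $4$. So Proposition \ref{prop:tiling} applies, and we obtain an antipodally invariant tiling.

Each corner corresponds to a maximal run of rays of one color. The run has even length by Proposition \ref{prop:colors}(a). In particular, at least two lines of each color pass through every node. Along an edge, the blue runs at the two endpoints are on the same side. Hence all corners of a tile have the same color, and adjacent tiles have different colors. From now on the two colors play symmetric roles.

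A \emph{chord} of a tile is a side or diagonal lying on a line of the color of the tile. Every line meeting the interior of a tile meets it in a chord. The number of chords at each corner is even and positive. We use the following terms.
\begin{itemize}
\item A side of a tile is \emph{solid} if it is a chord, and \emph{free} otherwise. An edge lying on no line is \emph{blank}. Every other edge is solid for exactly one of its two tiles.
\item The \emph{size} $s$ of a tile is its number of sides plus its number of solid sides.
\item A corner is \emph{narrow} if it has exactly two chords. It then contains exactly one black sector, and is called odd or even accordingly.
\item A node is \emph{light} if its multiplicity is $4$, and \emph{heavy} if it has at least eight edges.
\end{itemize}
A corner with $k$ chords belongs to a tile of size at least $k+3$. So Proposition \ref{prop:colors}(b) and (d) give:
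\begin{itemize}
\item[(N1)] A light node has four narrow corners, alternately odd and even.
\item[(N2)] At a node that is neither light nor heavy, a corner adjacent to a narrow corner has at least six chords, and its tile has $s\geq9$.
\end{itemize}

A \emph{pentagram} is a pentagon whose chords are its five diagonals. A \emph{bowtie} is a quadrilateral whose chords are its diagonals and two opposite sides. A \emph{$W$-tile} is a pentagon $12345$ with chords $12,24,45,53,31$ (Figure \ref{fig:tiles}).

\begin{figure}[htbp]
\centering
\begin{tikzpicture}[scale=0.95]
\draw[very thick] (90:1)--(210:1)--(330:1)--cycle;
\begin{scope}[xshift=3cm]
\draw[dashed] (45:1)--(135:1)--(225:1)--(315:1)--cycle;
\draw[very thick] (45:1)--(135:1)--(315:1)--(225:1)--cycle;
\end{scope}
\begin{scope}[xshift=6cm]
\draw[dashed] (90:1)--(162:1)--(234:1)--(306:1)--(18:1)--cycle;
\draw[very thick] (90:1)--(234:1)--(18:1)--(162:1)--(306:1)--cycle;
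\end{scope}
\begin{scope}[xshift=9.3cm]
\draw[dashed] (90:1)--(162:1)--(234:1)--(306:1)--(18:1)--cycle;
\draw[very thick] (234:1)--(162:1)--(18:1)--(306:1)--(90:1)--cycle;
\foreach \a/\t in {234/1,162/2,90/3,18/4,306/5} \node at (\a:1.27) {\small $\t$};
\end{scope}
\end{tikzpicture}
\caption{A triangle, a bowtie, a pentagram and a $W$-tile. Chords are thick.}
\label{fig:tiles}
\end{figure}

\begin{proposition}\label{prop:small}
\begin{itemize}
\item[(a)] The tiles with $s\leq5$ are the pentagrams. Those with $s=6$ are the triangles, the bowties, and the hexagons without solid sides. Those with $s=7$ are the $W$-tiles, the pentagons with exactly two solid sides meeting at a corner with four chords, the hexagons with one solid side, and the heptagons with none.
\item[(b)] If a tile has a narrow odd corner with two free sides, then $s\geq8$. If this tile is a hexagon, it has two opposite solid sides. In particular, all corners of a pentagram are even.
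\end{itemize}
\end{proposition}

\begin{proof}
(a) In a triangle or a quadrilateral, the chords form a cycle through all corners. In a pentagon, a corner with a free side has exactly two chords, and a corner with two free sides has both diagonals as chords. This excludes pentagons with exactly one solid side, and determines those with zero or two.

(b) Let $z$ be the corner. We may assume that the tile has at most seven corners. Then no four chords pass through an interior point. By Proposition \ref{prop:colors}(b) and (c), the black chamber at $z$ reaches another corner $v$ of the tile. The segment $zv$ is a diagonal, and no chord crosses it.

Consider the corners strictly on one side of $zv$. The one adjacent to $z$ has at least two chords and is not joined to $z$. Hence there are at least three such corners, or exactly two joined by a solid side. So each side of $zv$ contributes at least $3$ to $s$, and $z,v$ contribute $2$. Both assertions follow.
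\end{proof}

We say that a tile has \emph{type T} if it is a triangle without heavy nodes, \emph{type B} if it is a bowtie without heavy nodes, and \emph{type X} otherwise.

\subsection{Neighborhoods of pentagrams}\label{subsec:penta}

Euler's formula will show that pentagrams must be abundant. In this subsection we restrict their surroundings, using the fact that two lines meet only once in $\PP^2_\R$. When we list all nodes on a line, we identify antipodal points.

A pentagram is \emph{light} if all its nodes are light, and \emph{complete} if it is light and has no blank side. A triangle sharing a side with a light pentagram is odd at both ends of that side, by (N1). A triangle is a black chamber, so its third corner is even. In particular,
\begin{equation}\label{eq:onebase}
\text{a triangle shares a side with at most one light pentagram.}
\end{equation}

Let $P$ be a complete pentagram, say blue, with corners $p_j$ ($j\in\Z/5$). Let $N_j$ be the red tile across $p_jp_{j+1}$, and $\Psi_j$ the blue tile opposite to $P$ at $p_j$. The rays at $p_0$, in cyclic order, point towards $p_1,p_2,p_3,p_4$ and then away from these points in the same order. Thus:
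\begin{itemize}
\item[$(*)$] Turning at $p_0$ from the side $p_0p_1$ through $N_0$, we first meet the red ray continuing $p_4p_0$, and then the blue ray continuing $p_3p_0$. Here $p_3$ is the corner opposite to the side $p_0p_1$.
\end{itemize}

An \emph{end} is a pair $(N_j,p)$ with $p\in\{p_j,p_{j+1}\}$. Its \emph{edge} is the side of $N_j$ at $p$ other than $p_jp_{j+1}$. This edge is red, blue or blank. The end is \emph{short} if its edge $pb$ is blue and $b$ is joined by a chord of $N_j$ to the other point of $\{p_j,p_{j+1}\}$. Otherwise it is \emph{long}. The ends of a triangle are long. An end of a bowtie is short unless its edge is blank.

\begin{proposition}\label{prop:short}
The ends $(N_j,p_j)$ and $(N_{j+2},p_{j+3})$ are not both short.
\end{proposition}

\begin{proof}
Suppose that they are, with $j=0$. By $(*)$, both edges lead to the intersection $b$ of the blue line $p_0p_3$ and the red line $p_1p_2$. The only nodes on these lines are then $b,p_0,p_3$ and $b,p_1,p_2$, respectively. Lines of different colors always meet at a node. Hence every line not containing $b$ is a side or diagonal line of $P$.

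The red line $p_4p_0$ and the blue line $p_1p_3$ meet at a node $a\neq b$. Every other side or diagonal line of $P$ meets one of these two lines at a corner of $P$, so it misses $a$. At least two further lines pass through $a$, and both must contain $b$. This is impossible.
\end{proof}

\begin{proposition}\label{prop:opp}
Suppose that both ends at $p_1$ are short, and that $\Psi_1$ is a triangle $p_1xx'$ whose side $xx'$ belongs to a complete pentagram $P^*$. Then $N_3$ is not a triangle.
\end{proposition}

\begin{proof}
Let $x$ be the corner of $N_0$. It lies on the line $p_4p_0$, and $x'$ lies on $p_3p_2$. By $(*)$ for $P^*$, these two lines meet at the corner $v$ of $P^*$ opposite to $xx'$. If $N_3$ is a triangle, its third corner is also their intersection. Then the only nodes on $p_4p_0$ are $v,x,p_0,p_4$. They are light, so there are exactly eight blue lines. These are the five side lines of $P^*$ and the lines $p_0p_2$, $p_0p_3$, $p_2p_4$.

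Let $R$ be the second red line through $x$. It carries a diagonal of $P^*$, and meets four side lines of $P^*$ at the two light endpoints of that diagonal. The other four blue lines meet $R$ in groups of at least two. So two of $p_0p_2$, $p_0p_3$, $p_2p_4$ meet on $R$. Their intersections are $p_0$, $p_2$ and a double point inside $P$. But $p_0\notin R$ by the choice of $R$. Also $p_2\notin R$, since the line $x'p_2$ meets $R$ at a double point inside $P^*$. This is a contradiction.
\end{proof}

Call $p_j$ \emph{special} if $\Psi_j$ is a light pentagram whose two sides at $p_j$ are blank. Call $P$ \emph{critical} if, for some numbering, $p_1$ is special, $N_2,N_4$ have type T, and $N_0,N_1,N_3,\Psi_0,\Psi_2,\Psi_3,\Psi_4$ have type B. The numbering is then unique up to the reflection $p_0\leftrightarrow p_2$, $p_4\leftrightarrow p_3$. Listing corners cyclically, we write
\begin{gather*}
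N_0=p_0p_1ab,\qquad N_1=p_2p_1a'c,\qquad N_3=p_3p_4uu',\\
N_4=p_4p_0z,\qquad \Psi_0=p_0byz,\qquad \Psi_4=p_4uy'z.
\end{gather*}
The edges $p_0b$, $p_2c$, $p_4u$, $p_3u'$ are solid sides of blue bowties, so the corresponding ends are short. The nodes $z,b,u$ are light by (N2). Let $\Theta$ be the red tile opposite to $N_4$ at $z$. It is even at $z$, and its sides $zy$, $zy'$ are blue, hence free.

\begin{proposition}\label{prop:critical}
Let $P$ be critical. For at least one of the two numberings, the following hold.
\begin{itemize}
\item[(a)] If $x\in\{y,y'\}$ is light, then $\Theta$ is even at $x$, and no tile at $x$ other than $\Theta$ is a pentagram.
\item[(b)] The tile across the side $uu'$ of $N_3$ is not a complete pentagram.
\item[(c)] If $\Theta$ has at most six corners, then $y,y'$ are light, and for some $x\in\{y,y'\}$ the side of $\Theta$ at $x$ other than $xz$ is solid or blank. If $\Theta$ is a pentagram, this side is blank for both choices of $x$.
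\end{itemize}
\end{proposition}

\begin{proof}
(a) The bowtie $\Psi_0$ is even at $p_0$ and odd at $z$. Applying Proposition \ref{prop:colors}(c) to its two black triangles, we see that it is even at $b$ and odd at $y$. So $\Theta$ is even at $y$. The only other even corner at $y$ belongs to the tile across $by$. That tile is odd at $b$, so it is not a pentagram. The same argument applies to $y'$.

(b) Suppose that this tile $P'$ is a complete pentagram. By $(*)$, its corner opposite to $uu'$ lies on the lines $p_1p_4$ and $p_1p_3$. So $P'$ or its antipode is a complete blue pentagram with a corner at $p_1$. It is not $P$, since neither $u$ nor its antipode is a corner of $P$. It is not $\Psi_1$, which has blank sides. This is a contradiction.

(c) Let $z^*$ be the third corner of $N_2$. We first claim that
\begin{equation}\label{eq:claim}
\text{no blue line through $a$ contains any of } p_0,\ p_1,\ p_3,\ p_4,\ z,\ z^*.
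\end{equation}
The edge $p_1a$ is blank, $a$ lies on the red line $p_4p_0$, and the blue lines through $p_3$ contain $p_0$ or $p_1$. This settles the first four points. A blue line through $a$ meets the interior of $\Psi_1$. By symmetry, it remains to show that the blue lines $zb$ and $zy$ do not.

The three red lines $p_0p_1$, $p_1b$, $ba$ bound a spherical triangle $\Delta=p_1bt$ containing $\Psi_1$. Its angle at $b$ is a single sector, so the line $zb$ does not enter $\Delta$. The points $z,p_0,p_1,t$ lie in this order on a great circle. The line $ba$ enters neither $\Psi_0$ nor $N_0$, so it has the whole arc from $z$ to $t$ on one side. This arc therefore has length at most $\pi$. Hence $p_1$ and $t$ lie in the closed hemisphere bounded by the line $zy$ that contains $p_0$, and so does $b$. Thus the line $zy$ does not enter $\Delta$. This proves (\ref{eq:claim}).

Suppose that $\Theta$ has at most six corners. Then $y,y'$ are light by (N2). Let $zv$ and $zv'$ be the chords of $\Theta$ at $z$, with $zv$ nearer to $y$. They lie on the lines $p_3p_4$ and $p_0p_1$, respectively. Say that $\Theta$ \emph{closes at $y$} if $yv$ is a blue side of $\Theta$. This side then continues the diagonal $p_0y$ of $\Psi_0$, so $v$ lies on the line $p_0p_2$. Define closing at $y'$ in the same way; in that case $v'$ lies on the line $p_2p_4$.

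If $\Theta$ closes at $y'$, then $v'$ and $c$ both lie on $p_0p_1$ and $p_2p_4$. So the only nodes on $p_0p_1$ are $c,p_1,p_0,z$. By (\ref{eq:claim}), both blue lines through $a$ contain $c$. This is impossible, as $a$ is not on $p_0p_1$.

If $\Theta$ has at most six corners and closes at $y$ for both numberings, then the only nodes on $p_3p_4$ are $v,z,p_4,p_3,z^*$. Both blue lines through $a$ then contain $v$. This is impossible too, as $a$ is not on $p_3p_4$.

So we may choose the numbering such that either $\Theta$ has at least seven corners, or it closes at neither $y$ nor $y'$. In a polygon with at most six corners, one of any two diagonals from $z$ cuts off a single corner. In a pentagon both do. Hence $yv$ or $y'v'$ is a side that is not blue, and in a pentagram both are. This proves (c).
\end{proof}

For each critical pentagram we fix such a numbering, and in case (c) such a node $x$.

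\subsection{Discharging}\label{subsec:discharge}

Cut each blank edge into two \emph{half-edges}, one at each endpoint. Give each half-edge the charge $2$. Give a tile of size $s$ with $h$ heavy nodes the charge
\[
4(s-6)+3h .
\]
Let $f_b$ be the number of blank edges and $d_p$ the number of edges at a node $p$. Then $\sum s=3f_1-f_b$, and Euler's formula gives
\[
\sum_{\text{tiles}}4(s-6)+4f_b+\sum_{\text{nodes}}(6d_p-24)=-48 .
\]
We have $6d_p-24\geq3d_p$ at heavy nodes and $d_p=4$ at the others. So the total charge is at most $-48$.

We now move charge by the following rules. The first two concern pentagrams in general.
\begin{itemize}
\item[(R0)] A pentagram with a heavy node chooses one, $v$, and takes $1$ through the side following $v$ counterclockwise. A pentagram that is not light and has no heavy node chooses a node $v$ that is not light, and takes $2$ through each side at $v$. The payer is the half-edge at $v$ if the side is blank, and the tile across the side otherwise.
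\item[(R1)] A light pentagram takes $2$ from each tile of type X lying across one of its non-blank sides. There is one exception. A $W$-tile that pays by (R2) through its side $23$ pays only $1$ through $12$, and is said to be \emph{reduced} at the node $2$. The same applies to its sides $43$ and $54$ and the node $4$.
\end{itemize}
In (R2), (R3), (R5) and (R6), $P$ is a complete pentagram, with the notation of \S\ref{subsec:penta}.
\begin{itemize}
\item[(R2)] For each end $(N,p_j)$ such that $N$ has type T and $\Psi_j$ does not have type B, the tile $\Psi_j$ pays $1$ to $P$ through the edge of that end.
\item[(R3)] For each long end $(N,p_j)$ with a blue edge, such that $N$ is not a $W$-tile and the other red tile at $p_j$ has type T, the tile $N$ pays $1$ to $P$ through that edge.
\item[(R4)] A half-edge at a light node gives all that it has left after (R6) to the complete pentagram at that node, if there is one. Otherwise it gives this to the light pentagram having its edge as a side, if there is one.
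\item[(R5)] For each special $p_j$, the pentagram $P$ pays $1$ to $\Psi_j$.
\item[(R6)] A critical $P$ takes $1$ more. If $\Theta$ has at most six corners and its second side at $x$ is blank, the payer is the half-edge of this side at $x$. Otherwise $\Theta$ pays, through its side $zy'$, and we call $z$ a \emph{paying corner} of $\Theta$.
\end{itemize}

We record two facts about (R6). First, the corner $z$ of $\Theta$ determines $N_4$, and hence $P$ by (\ref{eq:onebase}). A paying half-edge determines $\Theta$, as the tile along it that is even at $x$, and hence determines $z$. So each corner and each half-edge pays at most once. By Proposition \ref{prop:critical}(a), (R6) never lowers what a complete pentagram receives by (R4).

Second, if $z$ is a paying corner of $\Theta$, then $y'$ is not. Otherwise the tile across the side $y'u$ of $\Psi_4$ would be a triangle whose side opposite to $y'$ belongs to a complete pentagram. That pentagram would lie across $uu'$, contrary to Proposition \ref{prop:critical}(b).

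We show that all final charges are nonnegative. This is clear for half-edges: under (R0) a half-edge at a heavy node pays $1$ to at most two pentagrams, and any other half-edge pays $2$ to at most one, by (N2).

\begin{proposition}\label{prop:payers}
A tile that is not a pentagram ends with nonnegative charge. A pentagram pays only by {\rm(R5)}.
\end{proposition}

\begin{proof}
Rules (R0) and (R1) use solid sides of the payer, and take at most $2$ through each. A side used by (R1) has two light odd corners. The remaining rules use free sides, as follows.
\begin{itemize}
\item In (R2), the tile across the side has type T. One endpoint is light and even for the payer. The other is light and odd, or else the payer has $s\geq9$ by (N2).
\item In (R3), the tile across the side is $\Psi_j$, which has a free side and so is not a triangle. One endpoint is light and odd, and lies on a solid side used by (R1).
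\item In (R6), the tile across the side has type B. Neither the paying corner nor its two neighbors is a light odd corner. The payer has two adjacent free sides, and has a solid side or at least seven corners.
\end{itemize}
So a pentagram makes none of these payments, and no side is used by two different rules. A free side pays at most $1$, unless (R3) uses it from both endpoints. Call such a side \emph{double}; it lies between two solid sides. A tile with $D$ double sides thus pays at most $s+D$, and $D\leq s/3$.

\emph{Size at least $9$.} Here $4s/3\leq4(s-6)$.

\emph{Size $8$.} The charge is at least $8$, so we may assume that there is a double side $23$, with $12$ and $34$ solid. The corners $1,2,3,4$ are narrow and odd, and $13$, $24$ are not chords. In a pentagon, either $14$ is a chord and $s=7$, or $15$ and $45$ are chords and $s=9$. So the tile is a hexagon whose only solid sides are $12$ and $34$, and $D=1$. By Proposition \ref{prop:small}(b) and the list above, the side $56$ pays nothing. The total payment is at most $8$.

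\emph{Size $7$.} Here $D=0$, since (R3) excludes $W$-tiles. If $h\geq1$, the charge is at least $7$. Let $h=0$. The charge is $4$, and (R0) does not apply. There are four cases.
\begin{itemize}
\item In a $W$-tile, the sides $12,23$ pay at most $2$ together, and so do $45,34$. If $51$ pays, one of its corners is even, and the solid side at that corner pays nothing. So the total is at most $4$.
\item In the other pentagon, both solid sides contain a node that is not light. Only the three free sides can pay.
\item In a hexagon, (R2) and (R3) can use only the two sides adjacent to the solid side, by Proposition \ref{prop:small}(b). Together they take at most $2$. If (R6) applies, the paying corner is next to an even endpoint of the solid side. Then (R1) does not apply, and there are at most two paying corners. So the total is at most $4$.
\item A heptagon pays only by (R6). Each paying corner has a non-paying neighbor, so there are at most four paying corners.
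\end{itemize}

\emph{Size $6$.} Hexagons and tiles of type T or B pay nothing. Rules (R3) and (R6) do not apply to triangles or bowties. If $h\geq2$, the charge is at least $6=s$. So let the tile be a triangle or bowtie with exactly one heavy node $v$; its charge is $3$.

A triangle pays at most $2$ through the side opposite to $v$. By the counterclockwise convention, it pays at most $1$ in all through the other two sides. A bowtie pays at most $1$ through the solid side at $v$, at most $2$ through the other solid side, and nothing through the free side at $v$. If the other free side pays $1$, it has a light even corner. The tile across the solid side at that corner is odd there, so it is not a pentagram, and that solid side pays nothing. In every case the total is at most $3$.
\end{proof}

\begin{proposition}\label{prop:income}
A complete pentagram receives at least $4$ by {\rm(R1)--(R4)}.
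\end{proposition}

\begin{proof}
Let $\mathcal U$ be the set of those $N_j$ that do not have type T. We use three observations.
\begin{itemize}
\item[(a)] A member of $\mathcal U$ with a long end brings at least $2$, or at least $1$ if it is reduced. Indeed, it has type X, or it has type B and the edge of that end is blank. By Proposition \ref{prop:short}, if $N_j,N_{j+2}\in\mathcal U$, then one of them has a long end.
\item[(b)] If $N_{j-1}$ and $N_j$ have type T, then $\Psi_j$ has two adjacent free sides, and pays $2$ by (R2).
\item[(c)] Suppose that $N_3\in\mathcal U$ has two long ends, and that $k$ of the tiles $N_2,N_4$ have type T. Then $P$ receives at least $2+k$ from $N_3$, $\Psi_3$, $\Psi_4$ and the half-edges at the ends of $N_3$.
\end{itemize}
To see (c), note that a reduced tile has a short end at the node where it is reduced, so $N_3$ is not reduced. If $N_3$ has type B, both edges are blank and we get $4$. If it is a $W$-tile, attached along $12$, then $23$ is blank and we get $2+2$. Otherwise $N_3$ pays $2$, and each end next to a tile of type T brings at least $1$ more. This comes from (R2), (R3) or (R4), according as the edge of the end is red, blue or blank.

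\emph{Suppose first that no $N_j$ is reduced} at a node of $P$. If (b) applies at two corners, we are done. If it applies at exactly one, say $p_1$, then $N_2,N_4\in\mathcal U$, and (a) gives $2$ more.

If (b) applies nowhere, we may assume $N_0,N_1,N_3\in\mathcal U$. We are done if two members of $\mathcal U$ have a long end. Otherwise Proposition \ref{prop:short}, applied to the pairs $N_1,N_3$ and $N_3,N_0$, shows that the only such member is $N_3$, and that both its ends are long. Applied to the pairs $N_0,N_2$ and $N_4,N_1$, it shows that $N_2$ and $N_4$ have type T. So (c) gives $4$.

\emph{Suppose now that some $N_j$ is reduced}, say $N_0$ at $p_1$. If every $N_j$ is reduced at $p_{j+1}$, we get $5$. So we may assume that $N_1$ is not reduced at $p_2$. The tile $N_0$ pays $1$, and its end at $p_1$ is short. The tile $\Psi_1$ is a triangle whose side opposite to $p_1$ belongs to a complete pentagram. In particular, the end $(N_1,p_1)$ has a blue edge and $N_1\in\mathcal U$.

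If $(N_1,p_1)$ is short, then $N_3\in\mathcal U$ by Proposition \ref{prop:opp}, and both its ends are long by Proposition \ref{prop:short}. If $N_4$ has type T, (c) gives $3$ more. If not, (c) gives $2$ more, and (a) for the pair $N_4,N_1$ gives a further $1$.

If $(N_1,p_1)$ is long, then $N_1$ has type X and is not reduced, so it pays $2$. We need $1$ more. If $N_3\in\mathcal U$, its end at $p_3$ is long and (a) applies. If $N_3$ has type T, then (b) applies at $p_3$ or $p_4$, or else (a) applies to the pair $N_2,N_4$.
\end{proof}

\begin{proposition}\label{prop:final}
Every pentagram ends with nonnegative charge.
\end{proposition}

\begin{proof}
The initial charge is $-4+3h$. For a pentagram that is not light, (R0) suffices.

Let $P$ be complete. If it has no special corner, Proposition \ref{prop:income} applies. Each special corner brings $4$ by (R4) and costs $1$ by (R5). So we may assume that $p_1$ is the only special corner, and that $P$ receives nothing else by (R1)--(R4).

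Then no $N_j$ has type X, and only the two ends at $p_1$ have blank edges. Thus $N_0,N_1$ have type B, with short ends at $p_0$ and $p_2$. By Proposition \ref{prop:short}, $N_2$ and $N_4$ have type T. Since (R2) does not apply, $\Psi_0,\Psi_2,\Psi_3,\Psi_4$ have type B, and therefore $N_3$ has type B. So $P$ is critical, and (R6) supplies the missing $1$.

Finally, let $P$ be light with $k\geq1$ blank sides. Ignore (R6) for the moment. A corner with two blank sides brings at least $1$, by (R4) or (R5).

We claim that a non-blank side meeting a blank side, at a node $p$ say, brings at least $2$. If the tile opposite to $P$ at $p$ is not a complete pentagram, the half-edge at $p$ pays this. Otherwise the tile across the non-blank side has two solid sides at $p$. It is neither a bowtie nor a $W$-tile, and it is not a triangle by (\ref{eq:onebase}). So it pays $2$ by (R1), which proves the claim.

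Hence $P$ receives at least $5$ if $k=5$, at least $3+2$ if $k=4$, and at least $2+2$ if $k\leq3$.

Rule (R6) affects this count only if $P$ is the tile $\Theta$ of a critical pentagram. By Proposition \ref{prop:critical}, the sides $zy,zy'$ are then non-blank, the other sides at $y$ and $y'$ are blank, and each of their half-edges at $y,y'$ still gives $P$ at least $1$. The fifth side brings $2$ if it is non-blank. If it is blank, each of its two corners brings $1$. So the total is again at least $4$.
\end{proof}

By Propositions \ref{prop:payers} and \ref{prop:final}, the total charge is nonnegative. But it is at most $-48$. This contradiction proves (iii), and completes the proof of Theorem \ref{thm:main}.

\end{document}
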